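\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate,cite}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Symplectic embeddings of the $\ell_p$-sum of two discs\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We determine the symplectic inner and outer radii of the $\ell_p$-sum of two Lagrangian discs in $\R^{2n}$, for every $n\ge 2$ and every $0<p\le\infty$. For $p\ge2$, the inclusion into a ball is optimal exactly when $p\le (n+1)^2/2$. The outer radius of the Lagrangian bidisc is the perimeter of the regular $(n+1)$-gon inscribed in the unit circle.
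\end{abstract}

\section{Introduction and Results}

Gromov's non-squeezing theorem~\cite{Gr} showed that volume alone does not decide whether one domain embeds symplectically in another. In dimension four many embedding problems have since been solved by means of embedded contact homology and inflation, see e.g.~\cite{McSch,CG}. These tools are specific to that dimension, and far fewer optimal embeddings are known beyond it. We refer to~\cite{Sch} for a survey, and to~\cite{OApack} for a recent result on ball packings in higher dimensions.

\medskip

Ramos~\cite{Ra} computed the symplectic inner and outer radii of the product of two Lagrangian discs in $\R^4$. Ostrover and Ramos~\cite{OR} did the same for the $\ell_p$-sum of these discs with $1\le p\le\infty$, and discovered a transition from rigidity to flexibility at $p=9/2$. In higher dimensions, the inner radius of the product is known to be $4$ by~\cite{Ka,Br1}, and the preprint~\cite{OApolar} extends this to the product of any symmetric convex body with its polar. For $\ell_p$-sums, Bro\'ci\'c~\cite{Br2} bounded the inner radius by the number $A(p)$ below. We know of no earlier computation of the outer radius in dimension six or more, apart from the round case $p=2$. In this paper we compute both radii in every dimension and for every exponent, including the non-convex range $p<1$.

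\medskip

We identify $\R^{2n}$ with $\C^n$ by $z=\xx+i\yy$, and use the form $\omega_0=\sum dx_j\wedge dy_j$. The symbol $\hookrightarrow$ stands for a symplectic embedding, and $B^{2n}(c)=\{\pi\|z\|^2<c\}$. The inner and outer radii of $X\subset\R^{2n}$ are
\[
r_S(X)=\sup\{c\mid B^{2n}(c)\hookrightarrow X\},\qquad R_S(X)=\inf\{c\mid X\hookrightarrow B^{2n}(c)\}.
\]
The domains we study are
\[
\X^n_p=\{\|\xx\|^p+\|\yy\|^p<1\}\quad(0<p<\infty),\qquad \X^n_\infty=\{\max(\|\xx\|,\|\yy\|)<1\}.
\]
With the convention $1/\infty=0$, put
\[
a(p)=2\pi\,4^{-1/p},\qquad A(p)=\frac{4\,\Gamma(1+1/p)^2}{\Gamma(1+2/p)}=\operatorname{area}(\X_p^1).
\]
As in~\cite{OR}, for $0\le v\le 4^{-1/p}$ we set
\begin{equation}\label{eq:g}
g_p(v)=2\int_{r_-}^{r_+}\sqrt{(1-r^p)^{2/p}-\frac{v^2}{r^2}}\,dr,\qquad r_\pm=\Bigl(\tfrac12\pm\sqrt{\tfrac14-v^p}\Bigr)^{1/p},
\end{equation}
and $g_\infty(v)=2(\sqrt{1-v^2}-v\arccos v)$. Finally, let
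\[
M(p)=\max_v\bigl(2\pi v+g_p(v)\bigr),\qquad \kappa_k(p)=\min_v\bigl(2\pi v+(k+1)g_p(v)\bigr).
\]

\begin{thm}\label{thm:main}
Let $n\ge2$ and $0<p\le\infty$. Then
\[
r_S(\X^n_p)=\begin{cases}
\min\{2a(p),M(p)\},&\text{if } n=2\text{ and }p<1/2,\\
a(p),&\text{if } p\le2,\text{ and }n\ge3\text{ or }p\ge1/2,\\
A(p),&\text{if } p\ge2,
\end{cases}
\]
and
\[
R_S(\X^n_p)=\begin{cases}
A(p),&\text{if } p\le2,\\
a(p),&\text{if } 2\le p\le (n+1)^2/2,\\
2\pi v_n+(n+1)g_p(v_n),&\text{if } p>(n+1)^2/2,
\end{cases}
\]
where $v_n$ is the unique solution of $g_p'(v_n)=-2\pi/(n+1)$. In particular,
\[
R_S(\X^n_\infty)=2(n+1)\sin\frac{\pi}{n+1}.
\]
\end{thm}

\begin{remark}
The case $n=2$, $p\ge1$ is the main theorem of~\cite{OR}, together with~\cite{Ra} for $p=\infty$. For $p\ge2$ the last two lines say that $R_S(\X_p^n)=\kappa_n(p)$. Both terms of the minimum in the first line occur: $M(p)\to a(1/2)$ as $p\to1/2$, while $M(p)\ge A(p)/2$ and $A(p)/a(p)\to\infty$ as $p\to0$. A minimum of the same shape was found for certain polygonal toric domains in~\cite{GHR}. We do not address whether the extrema defining $r_S$ and $R_S$ are attained.
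\end{remark}

The proof has three parts. We first bring $\X_p^n$ into a normal form which replaces the toric picture of~\cite{Ra,OR}. We then construct embeddings from plurisubharmonic functions with prescribed singularities. The matching obstructions come from holomorphic spheres and discs.

\subsection{A normal form for the $\ell_p$-sum}

Let $q(z)=\sum z_j^2=\|\xx\|^2-\|\yy\|^2+2i\langle\xx,\yy\rangle$, and let $V(z)=\|\xx\wedge\yy\|$ be the length of the angular momentum. Then $\|z\|^4=4V^2+|q|^2$. Define $\rho=(\rho_1,\rho_2):\C^n\to\R^2_{\ge0}$ by
\[
\rho_1=\tfrac\pi2\|z\|^2+\pi V,\qquad \rho_2=\tfrac\pi2\|z\|^2-\pi V,
\]
so that
\begin{equation}\label{eq:rho}
\rho_1+\rho_2=\pi\|z\|^2,\qquad \rho_1-\rho_2=2\pi V,\qquad \rho_1\rho_2=\tfrac{\pi^2}{4}|q|^2 .
\end{equation}
For a set $\Omega\subset\R^2_{\ge0}$ symmetric about the diagonal, put $X_\Omega=\rho^{-1}(\Omega)$. This set is invariant under $G=O(n)\times S^1$. When $n=2$, it is the toric domain over $\Omega$ in the unitary coordinates $(z_1\pm iz_2)/\sqrt2$. Let
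\[
\Omega_p=\Bigl\{m\in\R^2_{\ge0}\ \Big|\ |m_1-m_2|<a(p),\ \ \min(m_1,m_2)<g_p\Bigl(\frac{|m_1-m_2|}{2\pi}\Bigr)\Bigr\}.
\]
For $p\ge1$ this is the region found in~\cite{Ra,OR}. We write $X\preceq Y$ if every compact subset of $X$ has a neighborhood that embeds symplectically in $Y$. This relation is transitive.

\begin{thm}\label{thm:normal}
For all $n\ge2$ and $0<p\le\infty$ one has $\X^n_p\preceq X_{\Omega_p}\preceq\X^n_p$.
\end{thm}

\begin{prop}\label{prop:cc}
For $p\le2$ the set $\Omega_p$ is convex. For $p\ge2$ its complement in $\R^2_{\ge0}$ is closed, convex, and stable under adding vectors of $\R^2_{\ge0}$. In both cases $\overline{\theta\Omega_p}\subset\Omega_p$ for $0<\theta<1$, and
\begin{equation}\label{eq:incl}
\begin{aligned}
B^{2n}(a(p))&\subset X_{\Omega_p}\subset B^{2n}(A(p))&&\text{if }p\le2,\\
B^{2n}(A(p))&\subset X_{\Omega_p}\subset B^{2n}(a(p))&&\text{if }p\ge2.
\end{aligned}
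\end{equation}
\end{prop}

\subsection{Rigidity and flexibility}

Following~\cite{OR}, we call the problem of embedding $X$ into the dilates of $Y$ \emph{rigid} if $X\hookrightarrow rY$ holds only when $X\subset rY$.

\begin{thm}\label{thm:rigid}
Let $n\ge2$, and let $B\subset\R^{2n}$ be a ball centered at the origin.
\begin{enumerate}[(a)]
\item For $p\ge2$, the problem of embedding $\X^n_p$ into $B$ is rigid if and only if $p\le(n+1)^2/2$.
\item For $p\le2$, the problem of embedding $B$ into $\X_p^n$ is rigid if and only if $n\ge3$ or $p\ge1/2$.
\end{enumerate}
\end{thm}

Thus the value $9/2$ of~\cite{OR} is the first member of the sequence $(n+1)^2/2$. The number $n+1$ enters for the following reason. The part of $X_{\Omega_p}$ farthest from the origin lies along the cone $\{q=0\}$, and our embedding bends this cone into a hypersurface with a node. Some line through the node always has contact of order at least $n+1$ with the hypersurface, and such a line is the obstruction. The same argument handles all the targets between the ball and the cylinder.

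\begin{thm}\label{thm:cyl}
For $n\ge2$, $1\le k\le n$ and $2\le p\le\infty$,
\[
\inf\{c\mid \X_p^n\hookrightarrow B^{2k}(c)\times\C^{n-k}\}=\kappa_k(p).
\]
\end{thm}

\subsection{Lagrangian submanifolds of the ball}

For $p\le2$ the outer radius is governed by the Lagrangian submanifolds
\[
L_t=\{e^{i\theta}\xx\mid \theta\in\R,\ \xx\in\R^n,\ \pi\|\xx\|^2=t\}.
\]
On $L_t$ the form $\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$ equals $\frac{t}{2\pi}d\theta$, and $\theta$ is defined modulo $\pi$. So the periods of $\lambda_0$ form the group $\frac t2\Z$.

Cieliebak and Mohnke~\cite{CM} proved that every Lagrangian torus in $B^{2n}(c)$ bounds a disc of positive area at most $c/n$, and asked what happens for other Lagrangians; see~\cite{FL} for recent work on the aspherical case. For $n\ge3$ the submanifold $L_t$ is not aspherical, and we use the following result instead.

\begin{thm}\label{thm:lag}
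Let $n\ge3$. Every closed Lagrangian submanifold of $B^{2n}(c)$ bounds a non-constant holomorphic disc of area less than $c/2$.
\end{thm}

The submanifolds $L_t$ with $t<c$ show that the constant $1/2$ cannot be lowered.

\vskip 6pt

\noindent{\bf Structure of the paper:} Section~\ref{sec:normal} contains the proofs of Theorem~\ref{thm:normal} and Proposition~\ref{prop:cc}. The embeddings are constructed in Section~\ref{sec:emb}. The obstructions, including Theorem~\ref{thm:lag}, are established in Section~\ref{sec:obs}. In Section~\ref{sec:main} we deduce Theorems~\ref{thm:main}, \ref{thm:rigid} and~\ref{thm:cyl}.

\section{Rotational symmetry and the normal form}\label{sec:normal}

We shall use that $g_p(v)$ is the area of the planar region
\begin{equation}\label{eq:slice}
\Bigl\{(r,s)\ \Big|\ r>0,\ \bigl(r,\sqrt{s^2+v^2/r^2}\,\bigr)\in\X^1_p\Bigr\}.
\end{equation}
In particular $g_p$ is continuous, it is positive on $[0,4^{-1/p})$, and $g_p(0)=A(p)/2$, $g_p(4^{-1/p})=0$.

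\subsection{Straightening the $\ell_p$-sum}

Put $\sigma=\pi\|z\|^2$, and $\vartheta=\arg q$ where $q\ne0$. The Hamiltonian flow of $\sigma$ is scalar rotation with period one, so $\{\sigma,\vartheta\}$ is a constant, equal to $\pm4\pi$. The polynomial $V^2$ is a function of the moment map of $O(n)$. It therefore Poisson commutes with all $O(n)$-invariant functions.

\begin{proof}[{\bf Proof of Theorem~\ref{thm:normal}}]
We first describe $\X_p^n$ in terms of $V$, $\sigma$ and $\vartheta$. If $V=v$ and $q=te^{i\vartheta}$, then $X=\|\xx\|^2$ and $Y=\|\yy\|^2$ satisfy
\[
X+Y=\sqrt{t^2+4v^2},\qquad X-Y=t\cos\vartheta,\qquad XY=v^2+\tfrac14t^2\sin^2\vartheta .
\]
For $p\le2$, the quantity $X^{p/2}+Y^{p/2}$ is strictly increasing in $X+Y$ when $XY$ is fixed, and non-decreasing in $XY$ when $X+Y$ is fixed. For $p\ge2$ the same holds with $|X-Y|$ in place of $XY$, and this also applies to $\max(X,Y)$. So in all cases the function defining $\X^n_p$ is strictly increasing in $t$. At $t=0$ it is less than $1$ exactly when $v<4^{-1/p}$. Hence
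\[
\X_p^n=\{V<4^{-1/p},\ \sigma<S(V,\vartheta)\}
\]
for a continuous function $S$ with $S(v,\vartheta)>2\pi v$. Here and below, points with $q=0$ have $\sigma=2\pi V$ and count as satisfying the inequality for $\sigma$.

Let $\bar S(v)$ be the average of $S(v,\cdot)$. Fix $v>0$, and put $r=\|\xx\|$ and $s=\langle\xx,\yy\rangle/\|\xx\|$. On $\{V=v\}$ one has $\|\yy\|^2=s^2+v^2/r^2$, and $(r,s)\mapsto q$ is a diffeomorphism from the half-plane $r>0$ onto $\C$. Since $\{r,s\}=\pm1$ and $V$ commutes with $r$ and $s$, the Jacobian of $(\sigma,\vartheta)$ with respect to $(r,s)$ is $\pm4\pi$. Computing the area of~\eqref{eq:slice} in the coordinates $(\sigma,\vartheta)$ gives
\[
g_p(v)=\frac1{4\pi}\int_0^{2\pi}\bigl(S(v,\vartheta)-2\pi v\bigr)\,d\vartheta=\frac{\bar S(v)-2\pi v}2 .
\]
By continuity this also holds for $v=0$. As $\sigma=2\pi V+2\rho_2$, we obtain
\[
X_{\Omega_p}=\{V<4^{-1/p},\ \sigma<\bar S(V)\}.
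\]

Now fix $v_1<4^{-1/p}$, and let $S_1(v,\vartheta)$ be a smooth compactly supported function of $(v^2,\vartheta)$ with $2\pi v<S_1<S$ for $0\le v\le v_1$. Let $\bar S_1$ be its average over $\vartheta$, and put
\[
Z=\{V\le v_1,\ \sigma\le S_1(V,\vartheta)\}\subset\X^n_p,\qquad \bar Z=\{V\le v_1,\ \sigma\le \bar S_1(V)\}\subset X_{\Omega_p}.
\]
For suitable $v_1$ and $S_1$ these compact sets contain any given compact subsets of $\X_p^n$ and $X_{\Omega_p}$, respectively. It thus suffices to map $Z$ onto $\bar Z$ by a symplectomorphism of $\C^n$.

Since $\bar S_1-S_1$ has zero average, there is a smooth function $K(V^2,\vartheta)$, compactly supported in $V^2$, along whose Hamiltonian flow $\dot\sigma=\bar S_1-S_1$. This flow preserves $V$ and $\vartheta$. The hypersurfaces
\[
\{V\le v_1,\ \sigma=(1-\tau)S_1+\tau\bar S_1\},\qquad 0\le\tau\le1,
\]
lie in $\{|q|>\delta\}$ for some $\delta>0$. Take a cut-off $\chi$ that vanishes near $0$ and equals $1$ on $[\delta,\infty)$. Then $H=\chi(|q|)K$ is smooth on $\C^n$, and its flow is complete because $\dot\sigma$ is bounded. The flow preserves $V$, fixes $\{q=0\}$, and carries the hypersurface with parameter $0$ onto the one with parameter $\tau$ in time $\tau$. No trajectory can cross this moving hypersurface, so the time-one map sends $Z$ onto $\bar Z$.
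\end{proof}

\subsection{The shape of $\Omega_p$}

Part (a) of the next lemma is proved in~\cite[Section 2.2]{OR} for $p\ge1$. We recall the computation, since we need it for all $p>0$.

\begin{lemma}\label{lem:g}
\begin{enumerate}[(a)]
\item On $(0,4^{-1/p})$ the derivative $g_p'$ is continuous. It tends to $-\pi$ at the left endpoint and to $-\pi\sqrt{2/p}$ at the right endpoint. It is strictly decreasing for $p<2$, constant for $p=2$, and strictly increasing for $p>2$.
\item For $n\ge2$ one has $a(p)\le\frac{n+1}{n}\,\kappa_n(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $p=\infty$ we have $g_\infty'(v)=-2\arccos v$. For $p<\infty$, differentiate~\eqref{eq:g} and substitute $r^p=\frac12\pm x\sqrt{(1/4-v^p)/(v^p+x^2)}$. This gives
\[
g_p'(v)=-\frac2p\int_0^\infty\sqrt{\frac{U-1}{U^{2/p}-1}}\;\frac{dx}{\frac14+x^2},\qquad U=\frac{\frac14+x^2}{v^p+x^2}>1.
\]
The quantity $U$ decreases with $v$. The quotient $(U^{2/p}-1)/(U-1)$ increases with $U$ if $p<2$ and decreases if $p>2$, which proves the monotonicity. At the right endpoint $U\to1$, and the limit is $-\frac2p\sqrt{p/2}\,\pi$. At $v=0$ the substitution $t=U^{1/p}$ turns the right-hand side into $-2\int_1^\infty \frac{dt}{t\sqrt{t^2-1}}=-\pi$.

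(b) Let $\theta=\pi/(n+1)$. The minimum defining $\kappa_n(\infty)$ is attained at $v=\cos\theta$, so
\begin{equation}\label{eq:kinf}
\kappa_n(\infty)=2(n+1)\sin\theta .
\end{equation}
Since $2^{-1/p}\X^1_\infty\subset\X_p^1$, the description~\eqref{eq:slice} gives $g_p(4^{-1/p}v)\ge4^{-1/p}g_\infty(v)$. Hence $\kappa_n(p)\ge4^{-1/p}\kappa_n(\infty)$. Finally $\sin\theta\ge\theta-\theta^3/6\ge\theta(1-\theta/\pi)$, that is, $\kappa_n(\infty)\ge2\pi n/(n+1)$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:cc}}]
Write $a=a(p)$ and $h(t)=|t|+2g_p(|t|/2\pi)$. Then
\[
\Omega_p=\{m\in\R^2_{\ge0}\mid |m_1-m_2|<a,\ m_1+m_2<h(m_1-m_2)\}.
\]
The function $h$ is even, with $h(0)=A(p)$ and $h(a)=a$. By Lemma~\ref{lem:g}, $h'(0)=0$ and $h'(a)=1-\sqrt{2/p}$. If $p\le2$, then $h$ is concave and $a\le h\le A(p)$. If $p\ge2$, then $A(p)\le h\le a$ on $[-a,a]$, and setting $h(t)=|t|$ for $|t|\ge a$ gives a convex function with slopes in $[-1,1]$. All the assertions follow.
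\end{proof}

\section{K\"ahler potentials and symplectic embeddings}\label{sec:emb}

We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Then $d^c(\pi\|z\|^2)=\lambda_0$, and $dd^c\log|\zeta|^2$ is the unit mass at $0\in\C$. We abbreviate plurisubharmonic to psh. Three standard tools will be used; for the first two see~\cite[Chapter I, \S5.E]{Dem}.
\begin{itemize}
\item The regularized maximum of two smooth strictly psh functions is smooth and strictly psh. It agrees with their maximum wherever they differ by at least $1$.
\item By Richberg's theorem, a continuous strictly psh function on a complex manifold is a uniform limit of smooth strictly psh functions.
\item By Moser's argument, two smooth strictly psh functions on $\C^n$ whose difference is constant outside a compact set define symplectomorphic forms. If both are $G$-invariant, the symplectomorphism is $G$-equivariant.
\end{itemize}

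\subsection{Embeddings from singular potentials}

Let $D_r=\{\|z\|\le r\}$. For a function $\psi=F(s,t)$ of $s=\pi\|z\|^2$ and $t=|q|^2$, with $F_s\ge0$, put
\begin{equation}\label{eq:moment}
\rho^\psi=F_s\,\rho+tF_t\,(1,1).
\end{equation}

\begin{lemma}\label{lem:moser}
Let $\psi$ be smooth, strictly psh and $G$-invariant near $D_r$. There is a $G$-equivariant diffeomorphism $\Phi$ of $\C^n$ such that, on $D_r$, one has $\Phi^*\omega_0=dd^c\psi$ and $\Phi$ intertwines the moment maps $\xi\mapsto d^c\psi(\xi)$ and $\xi\mapsto\lambda_0(\xi)$.

Suppose moreover that $\psi=F(s,t)$ as above. If $K\subset\R^2_{\ge0}$ is compact, symmetric and star-shaped about $0$, and $\rho^\psi(\partial D_r)\cap K=\emptyset$, then $X_K\subset\Phi(\operatorname{int}D_r)$.
\end{lemma}

\begin{proof}
Take the regularized maximum of $\psi$ and $C\pi(\|z\|^2-r'^2)$, with $r'$ slightly larger than $r$ and $C$ large. This extends $\psi|_{D_r}$ to an invariant strictly psh function which equals $C\pi\|z\|^2$, up to a constant, outside a compact set. Moser's argument followed by a dilation gives $\Phi$. It fixes the origin, which is the only fixed point of $G$. Both moment maps vanish there, so they correspond under $\Phi$.

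We have $d^c\psi=F_s\lambda_0+F_t\,d^c|q|^2$. The form $d^c|q|^2$ vanishes along the orbits of $O(n)$, and takes the value $2t$ on the generator of $S^1=\R/\Z$. So the moment of $O(n)$ is the standard one multiplied by $F_s$, and the moment of $S^1$ is $sF_s+2tF_t$. By~\eqref{eq:rho} this says that $\rho\circ\Phi=\rho^\psi$ on $D_r$. The set $X_K$ is connected, contains $0$, and misses $\Phi(\partial D_r)$, so it lies in $\Phi(\operatorname{int}D_r)$.
\end{proof}

Consider finitely many pairs $(\alpha_j,\beta_j)\in\R^2_{\ge0}\setminus\{0\}$, with $\beta_1=0$. Their \emph{polygon} is
\[
P=\operatorname{conv}\bigl\{(\alpha_j+\beta_j,\beta_j),\ (\beta_j,\alpha_j+\beta_j)\bigr\}_j+\R^2_{\ge0}.
\]
The link between logarithmic poles, Seshadri constants and embedded balls goes back to~\cite{Dem92,MP}. The gluing below follows Witt Nystr\"om~\cite{WN}; see also~\cite{Ev,OApolar} for recent uses of these ideas. We need a version for singularities that involve $q$.

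\begin{prop}\label{prop:glue}
Let $\Psi$ be a smooth strictly psh function on $\C^n$ tending to $+\infty$ at infinity, and let $w$ be a system of holomorphic coordinates centered at a point $o\in\C^n$. Suppose that $u:\C^n\setminus\{o\}\to\R$ is continuous and psh, that $u\le\Psi+O(1)$ at infinity, and that near $o$
\[
u\le\gamma+O(1),\qquad\text{where }\ \gamma=\max_j\bigl(\alpha_j\log\|w\|^2+\beta_j\log|q(w)|^2\bigr).
\]
Then $X_\Omega\preceq(\C^n,dd^c\Psi)$, where $\Omega=\R^2_{\ge0}\setminus P$.
\end{prop}

\begin{proof}
Let $K\subset\Omega$ be compact. We may assume that it is symmetric and star-shaped about $0$. Choose $\theta<1$ close to $1$ and a large integer $N$, and put $A_j=\lfloor N\theta^2\alpha_j\rfloor$, $B_j=\lfloor N\theta^2\beta_j\rfloor$. Then the pairs $(A_j,B_j)/N$ are non-zero and their polygon $P'$ is disjoint from $K$. For $0\le\epsilon\le1$ let
\[
\psi_\epsilon(w)=\pi\|w\|^2+\frac1N\log\Bigl(\epsilon+\sum_jT_j\Bigr),\qquad T_j=\|w\|^{2A_j}|q(w)|^{2B_j}.
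\]
This function is smooth and strictly psh, except at $w=0$ when $\epsilon=0$. Near $o$ one has $\psi_\epsilon\ge\psi_0\ge\theta^2\gamma$.

Let $\tilde u$ be a smooth strictly psh function on $\C^n\setminus\{o\}$ within distance $1$ of $\theta u+\frac{1-\theta}2\Psi$. Then $\tilde u-\Psi\to-\infty$ at infinity. Also $\tilde u-\psi_0\to-\infty$ at $o$, because $\tilde u\le\theta\gamma+O(1)$ and $\gamma\to-\infty$ there. Fix a small $r_2>0$, and choose $C$ with $\psi_1-C<\tilde u-2$ on $\{\|w\|=r_2\}$. Next choose $r_1<r_2$ with $\psi_0-C>\tilde u+2$ on $\{0<\|w\|\le r_1\}$. These choices do not depend on $\epsilon$.

For $\epsilon>0$, replace $\tilde u$ on $\{\|w\|\le r_2\}$ by the regularized maximum of $\tilde u$ and $\psi_\epsilon-C$. Then take the regularized maximum of the result and $\Psi-C'$, with $C'$ large. We obtain a smooth strictly psh function on $\C^n$ that equals $\psi_\epsilon-C$ near $\{\|w\|\le r_1\}$ and $\Psi-C'$ outside a compact set. By Moser's argument,
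\[
(D_{r_1},dd^c\psi_\epsilon)\hookrightarrow(\C^n,dd^c\Psi)\qquad\text{for every }0<\epsilon\le1.
\]
On the other hand,~\eqref{eq:moment} gives
\[
\rho^{\psi_\epsilon}=\rho+\sum_j\frac{T_j}{\epsilon+\sum_l T_l}\cdot\frac1N\Bigl(A_j\frac{\rho}{\rho_1+\rho_2}+B_j(1,1)\Bigr).
\]
The vector in parentheses lies on the segment from $(A_j+B_j,B_j)$ to $(B_j,A_j+B_j)$. Hence $\rho^{\psi_0}(\partial D_{r_1})\subset P'$, and so $\rho^{\psi_\epsilon}(\partial D_{r_1})$ misses $K$ for small $\epsilon$. By Lemma~\ref{lem:moser}, a neighborhood of $X_K$ embeds in $(D_{r_1},dd^c\psi_\epsilon)$.
\end{proof}

\subsection{Embeddings into a ball}

The following proposition is the source of the flexibility for large $p$. The use of truncated Taylor expansions of a defining polynomial is as in the work of Ito and Miura on Seshadri constants of hypersurfaces~\cite{IM}. The gluing along a subvariety is in the manner of~\cite{DP}.

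\begin{prop}\label{prop:ball}
Let $\alpha\ge0$, $\beta>0$ and $c=\alpha+(n+1)\beta$. Let $P$ be the polygon of the two pairs $(\frac{n+1}nc,0)$ and $(\alpha,\beta)$, and let $\Omega=\R^2_{\ge0}\setminus P$. Then $X_\Omega\preceq B^{2n}(c)$.
\end{prop}

\begin{proof}
For $2\le k\le n+1$ let
\[
f_k(z)=\sum_{j=1}^n\bigl(z_j^2+z_j^3+\dots+z_j^k\bigr),\qquad f=f_{n+1}.
\]
The only common zero of $f_2,\dots,f_{n+1}$ is the origin. Indeed, at such a zero the power sums of degrees $2,\dots,n+1$ vanish. If $\zeta_1,\dots,\zeta_l$ are the distinct non-zero coordinates and $\nu_i$ are their multiplicities, then $\sum\nu_i\zeta_i^k=0$ for $2\le k\le l+1$. By Vandermonde's determinant this forces $l=0$.

The functions $w_j=z_j(1+z_j+\dots+z_j^{n-1})^{1/2}$ are holomorphic coordinates near $0$, and in them $f=q(w)$. Consider the psh functions
\[
u_1=\alpha\log\|z\|^2+\beta\log|f|^2,\qquad u_2=\frac cn\log\sum_{k=2}^n\|z\|^{2(n-k)}|f_k|^2,
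\]
and the set $\mathcal N=\{z\ne0\mid |f(z)|\le\|z\|^{n+1}\}$. Let $2\le k\le n$. For $\|z\|\ge1$ we have $|f_k|\le C\|z\|^k$. For $z\in\mathcal N$ with $\|z\|\le1$ we have $|f_k|\le|f|+|f-f_k|\le C\|z\|^{k+1}$. Therefore, for some constant $C_1$,
\begin{equation}\label{eq:u2}
u_2\le c\log\|z\|^2+\frac cn\log\min(1,\|z\|^2)+C_1\qquad\text{on }\mathcal N.
\end{equation}
On the boundary of $\mathcal N$ in $\C^n\setminus\{0\}$ we have $u_1=c\log\|z\|^2$, and hence $u_2-C_1-1<u_1$. It follows that
\[
u=\begin{cases}\max(u_1,\,u_2-C_1-1)&\text{on }\mathcal N,\\ u_1&\text{elsewhere}\end{cases}
\]
is psh on $\C^n\setminus\{0\}$. It is finite and continuous, since the zeros of $f$ in $\C^n\setminus\{0\}$ are interior points of $\mathcal N$ at which $u_2$ is finite.

As $\deg f=n+1$, inequality~\eqref{eq:u2} shows that $u\le c\log\|z\|^2+O(1)$ at infinity. Near the origin it shows that
\[
u\le\max\Bigl(\tfrac{n+1}{n}c\log\|w\|^2,\ \alpha\log\|w\|^2+\beta\log|q(w)|^2\Bigr)+O(1).
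\]
We now apply Proposition~\ref{prop:glue} with $\Psi=c\log(1+\|z\|^2)$, for which $(\C^n,dd^c\Psi)$ is symplectomorphic to $B^{2n}(c)$.
\end{proof}

\subsection{Balls in four-dimensional convex toric domains}

For $n=2$ and $p<1/2$ we need one more construction. It is close in spirit to the distorted diamonds of~\cite{LMS}.

\begin{prop}\label{prop:diamond}
Let $n=2$, and let $\Omega\subset\R^2_{\ge0}$ be bounded, convex, symmetric and relatively open. If $\Omega$ contains $[0,c/2]^2$ and a point with $m_1>c$, then $B^4(c)\preceq X_\Omega$.
\end{prop}

\begin{proof}
We use unitary coordinates $(w_1,w_2)$ in which $X_\Omega$ is toric. For a large integer $N$ let $\mathcal S=\Omega\cap\frac1N\Z^2$ and
\[
\Psi=\frac1N\log\sum_{m\in\mathcal S}|w_1|^{2Nm_1}|w_2|^{2Nm_2}.
\]
This function is $G$-invariant, strictly psh, and tends to $+\infty$ at infinity. Its toric moment map is a weighted average of points of $\mathcal S$, so it takes values in $\Omega$. By Lemma~\ref{lem:moser}, $(\C^2,dd^c\Psi)\preceq X_\Omega$.

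Let $o=(1,1)$, let $\Lambda$ be the union of the lines $w_1=1$ and $w_2=1$, and put
\[
\gamma=c\log\|w-o\|^2,\qquad u_0=\tfrac c2\log|(w_1-1)(w_2-1)|^2\le\gamma.
\]
For $N$ large, $\mathcal S$ contains the vertices of a square $[0,c']^2$ with $c'\ge c/2$, so $u_0\le\Psi+O(1)$. It also contains a point with $m_1>c$ and its mirror image, so $\Psi-\gamma\to+\infty$ at infinity along $\Lambda$. Choose $C$ with $\Psi-C<\gamma$ on $\{\|w-o\|=1\}$. Then choose $R>1$ with $\Psi-C>\gamma$ on $\Lambda\cap\{\|w-o\|=R\}$. Define
\[
u_1=\begin{cases}\gamma,&\|w-o\|\le1,\\ \max(\gamma,\Psi-C),&1<\|w-o\|<R,\\ \Psi-C,&\|w-o\|\ge R.\end{cases}
\]
Away from $o$ this function is locally bounded. It is continuous and psh there, except along the compact set $E=\{\|w-o\|=R,\ \Psi-C\le\gamma\}$, which misses $\Lambda$. For $C'$ large, $u=\max(u_0,u_1-C')$ equals $u_0$ near $E$. Hence $u$ is finite, continuous and psh on $\C^2\setminus\{o\}$. It satisfies $u\le\Psi+O(1)$ at infinity and $u\le\gamma$ near $o$. Proposition~\ref{prop:glue}, applied to the single pair $(c,0)$, gives $B^4(c)\preceq(\C^2,dd^c\Psi)$.
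\end{proof}

\section{Obstructions from holomorphic curves}\label{sec:obs}

\subsection{Spheres of minimal area}

We begin with the formula
\begin{equation}\label{eq:lie}
\rho_1(z)=\pi\max\{|\langle z,\xi\rangle|^2\mid \|\xi\|=1,\ q(\xi)=0\}.
\end{equation}
To see it, write $\xi=(e_1+ie_2)/\sqrt2$ with $e_1,e_2\in\R^n$ orthonormal. Then $2|\langle z,\xi\rangle|^2=\|\xx'\|^2+\|\yy'\|^2+2\det(\xx',\yy')$, where $\xx',\yy'$ are the projections to the oriented plane spanned by $e_1,e_2$. This is largest for a suitably oriented plane containing $\xx$ and $\yy$. It follows from~\eqref{eq:lie} that $\log\rho_1$ is psh.

For $k\ge1$ let $T_k(\kappa)=\{\rho_1+k\rho_2\le\kappa\}$, a compact subset of $\C^n$. When $k=1$, the next lemma is the usual monotonicity inequality in a ball.

\begin{lemma}\label{lem:area}
Let $U$ be a bounded open neighborhood of $T_k(\kappa)$. Let $z:\Sigma\to U$ be a non-constant proper holomorphic map from a connected Riemann surface. Suppose that $z=O(\zeta)$ and $q(z)=O(\zeta^{k+1})$ in a local coordinate $\zeta$ at some point of $\Sigma$. Then $\int_\Sigma z^*\omega_0\ge\kappa$.
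\end{lemma}

\begin{proof}
For $m_1\ge m_2\ge0$, with the convention $0\log0=0$, put
\[
\psi_m=\sum_{i=1}^2\bigl(m_i\log\rho_i-m_i\log m_i+m_i\bigr).
\]
By~\eqref{eq:rho}, this differs by a constant from $(m_1-m_2)\log\rho_1+m_2\log|q|^2$, so it is psh. Moreover $\psi_m(z)\le\rho_1+\rho_2=\pi\|z\|^2$, with equality when $m=\rho(z)$. Let $\psi$ be the supremum of the $\psi_m$ over the compact set
\[
\{m\mid 0\le m_2\le m_1\le\sup\nolimits_U\rho_1,\ \ m_1+km_2\ge\kappa\}.
\]
Since $\psi_m(z)$ is upper semicontinuous in $(m,z)$, the function $\psi$ is psh. It equals $\pi\|z\|^2$ on $U\setminus T_k(\kappa)$. Hence $\psi\circ z$ is subharmonic and agrees with $\pi\|z\|^2$ outside a compact subset of the non-compact surface $\Sigma$. Consequently $\int_\Sigma z^*\omega_0=\int_\Sigma dd^c(\psi\circ z)$.

Near $\zeta=0$ the hypotheses give $\psi_m\circ z\le(m_1+km_2)\log|\zeta|^2+C$, uniformly in $m$. So $\psi\circ z\le\kappa\log|\zeta|^2+C$, and the positive measure $dd^c(\psi\circ z)$ has an atom of mass at least $\kappa$.
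\end{proof}

We use the following standard facts, see~\cite[Chapters 3--7]{MS} and~\cite{CM07}. Let $(W,\omega)$ be a closed symplectic manifold with $\omega(\pi_2(W))\subset c\Z$, and fix a spherical homology class of area $c$. For a compatible almost complex structure $J$ and a point $x\in W$, let $\mathcal M_x(J)$ be the space of $J$-holomorphic maps $u:\CP^1\to W$ in this class with $u(0)=x$, modulo reparametrizations fixing $0$. These spheres are simple and do not bubble, so $\mathcal M_x(J)$ is compact. For generic $J$ it is a closed oriented manifold, of dimension $2d$ say. To achieve this it suffices to perturb $J$ in an open set that all the spheres meet. If $\mathbb L\to\mathcal M_x(J)$ is the bundle of cotangent lines at $0$, the number $\langle c_1(\mathbb L)^d,[\mathcal M_x(J)]\rangle$ is independent of $x$ and of the regular $J$.

The next argument uses tangency conditions as in~\cite{CM07,CM}, but imposes them along the singular cone $\{q=0\}$.

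\begin{prop}\label{prop:tangent}
Let $1\le k\le n$. If a neighborhood of $T_k(\kappa)$ embeds symplectically in $B^{2k}(c)\times\C^{n-k}$, then $\kappa\le c$.
\end{prop}

\begin{proof}
After shrinking the neighborhood, we may regard the embedding $\varphi$ as taking values in $W=\CP^k\times\mathbb T^{2n-2k}$, where lines have area $c$ and the torus is large. We use the class of a line and the point $x=\varphi(0)$. The product complex structure is regular. For it $\mathcal M_x=\CP^{k-1}$ and $\mathbb L=\mathcal O(1)$, so $d=k-1$ and $\langle c_1(\mathbb L)^{k-1},[\mathcal M_x]\rangle=1$.

Let $U$ be a neighborhood of $T_k(\kappa)$ with compact closure in the domain of $\varphi$, and choose $J$ equal to $\varphi_*i$ on $\varphi(\overline U)$. No non-constant holomorphic sphere is contained in $\varphi(\overline U)$, so we can take $J$ to be regular.

For $u\in\mathcal M_x(J)$, the germ at $0$ of $q\circ\varphi^{-1}\circ u$ is holomorphic and lies in $\mathfrak m^2$, where $\mathfrak m$ is the ideal of germs vanishing at $0$. Its class in $\mathfrak m^2/\mathfrak m^{k+1}$ defines a section of a complex vector bundle of rank $k-1$ over $\mathcal M_x(J)$. This bundle has a filtration with quotients $\mathbb L^2,\dots,\mathbb L^k$, so its Euler number is $k!\ne0$. Hence the section vanishes at some $u$. We apply Lemma~\ref{lem:area} to $\varphi^{-1}\circ u$ on the component of $u^{-1}(\varphi(U))$ containing $0$, and get $\kappa\le c$.
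\end{proof}

\begin{prop}\label{prop:strip}
Let $Y=\{\rho_1-\rho_2<a\}\subset\C^n$. Then $r_S(Y)\le a$ if $n\ge3$, and $r_S(Y)\le2a$ if $n=2$.
\end{prop}

\begin{proof}
Consider the smooth hypersurface
\[
W=\{([z_0:z],t)\in\CP^n\times\C\mid q(z)=tz_0^2\},
\]
with the K\"ahler form $a\,\omega_{FS}+dd^c|t|^2$, where lines have $\omega_{FS}$-area one. The embedding $z\mapsto([1:z],q(z))$ pulls this form back to $dd^c\psi$, with $\psi=a\log(1+\|z\|^2)+|q|^2$. By~\eqref{eq:moment},
\[
\rho^\psi_2\ge|q|^2,\qquad \rho_1^\psi-\rho_2^\psi=a\,\frac{\sqrt{\|z\|^4-|q|^2}}{1+\|z\|^2}.
\]
So, for $a'<a$ and $C>0$, the set $K=\{m\in[0,C]^2\mid|m_1-m_2|\le a'\}$ misses $\rho^\psi(\partial D_r)$ when $r$ is large. By Lemma~\ref{lem:moser}, $Y\preceq W$.

The function $t:W\to\C$ is proper and holomorphic. If $J$ is standard outside $\{|t|\le T\}$, the maximum principle confines to this set every connected closed $J$-curve that meets it. Thus the theory recalled above applies to $W$ with such structures $J$. All spheres in $W$ have area in $a\Z$, and for the standard structure every holomorphic sphere lies in a fiber of $t$. Let $x$ be a point of a smooth fiber, which is a quadric of complex dimension $n-1$.

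If $n\ge3$, we use the class of a line in a fiber. The lines through $x$ have normal bundle $\mathcal O(1)^{n-3}\oplus\mathcal O^2$ in $W$, so they are regular. They form a quadric of dimension $n-3$, on which $c_1(\mathbb L)^{n-3}$ has degree $2$. Hence for every $J$ as above there is a $J$-sphere of area $a$ through each point of $\{|t|<T\}$.

If $n=2$, the fiber through $x$ is a sphere of area $2a$ with trivial normal bundle, and it is the only stable curve in its class through $x$. So the Gromov--Witten invariant of this class with one point constraint is $1$. For every $J$ there is then a stable $J$-curve of total area $2a$ through each point of $\{|t|<T\}$.

Given an embedded closed ball in $W$, choose $J$ standard on it and take the curve through its center. Lemma~\ref{lem:area} with $k=1$ gives the stated bounds.
\end{proof}

\subsection{Discs with boundary on a Lagrangian}

We start from Gromov's equation $\bar\partial u=v$, see~\cite{Gr}, together with the area bound for its solutions used by Sikorav~\cite{Si}. That argument produces one bubble. By working equivariantly and balancing the energy, we force the bubble to carry at most half of the available area.

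\begin{proof}[{\bf Proof of Theorem~\ref{thm:lag}}]
Let $L\subset B^{2n}(c)$ be a closed connected Lagrangian submanifold, and put $c_0=\max_L\pi\|z\|^2<c$. Suppose that all non-constant holomorphic discs with boundary on $L$ have area at least $c/2$. Fix $x\in L$. After a unitary transformation, $T_xL=\R^n$.

Let $\D$ be the closed unit disc. Let $\mathcal B$ be the Hilbert manifold of $W^{3,2}$-maps $u:(\D,\partial\D)\to(\C^n,L)$ such that $u(1)=u(-1)=x$ and $u|_{\partial\D}$ is contractible in $L$. These maps have zero symplectic area and zero Maslov index. Choose a real linear map $\ell:\C^n\to\C\times\R^{n-3}$ whose restriction to $i\R^n$ is onto, and which is so small that $|\ell(v)|<c-c_0$ whenever $\pi\|v\|^2\le c_0$. Define
\[
\mathcal F:\mathcal B\times\C^n\to W^{2,2}(\D,\C^n)\times(\C\times\R^{n-3}),
\]
\[
\mathcal F(u,v)=\Bigl(\partial_{\bar\zeta}u-v,\ \ \Bigl(\int_\D\zeta\,\|\partial_\zeta u\|^2\,dA,\,0\Bigr)+\ell(v)\Bigr).
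\]
The Cauchy--Riemann operator with Maslov index zero has index $n$. The two point constraints lower the index by $2n$, and the variable $v$ raises it by $2n$. So the first component of $\mathcal F$ has index $n$, and $\mathcal F$ is a smooth Fredholm map of index $n-(n-1)=1$. It is equivariant for the involution $\tau(u,v)=(u(-\,\cdot),-v)$ of the source and the involution $(\eta,b)\mapsto(-\eta(-\,\cdot),-b)$ of the target.

\smallskip
\emph{The zero set is compact.} If $\mathcal F(u,v)=0$, then $u-v\bar\zeta$ is holomorphic. Hence $v=\frac1{2\pi}\int_0^{2\pi}u(e^{i\theta})e^{i\theta}d\theta$, and $\pi\|v\|^2\le c_0$. Since $u$ has zero symplectic area, the measure $\mu=\|\partial_\zeta u\|^2dA$ has total mass $\int_\D\|\partial_{\bar\zeta}u\|^2dA=\pi\|v\|^2\le c_0$. The second equation gives $|\int\zeta\,d\mu|\le|\ell(v)|$.

Consider a sequence of zeros along which the gradient blows up. Pass to a subsequence for which $v$ converges and the measures $\mu$ converge weakly to a measure $\mu_\infty$. Then $|\int\zeta\,d\mu_\infty|<c-c_0$. There are no holomorphic spheres in $\C^n$, so by the usual rescaling argument~\cite[Chapter 4]{MS} a non-constant holomorphic disc with boundary on $L$ bubbles off at a point $\zeta_0\in\partial\D$. Thus $\mu_\infty(\{\zeta_0\})\ge c/2$, and
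\[
\Bigl|\int\zeta\,d\mu_\infty\Bigr|\ge\frac c2-\Bigl(c_0-\frac c2\Bigr)=c-c_0,
\]
a contradiction. So the gradients are uniformly bounded, and compactness follows from elliptic regularity.

\smallskip
\emph{There is exactly one fixed zero, and it is regular.} A zero fixed by $\tau$ has $v=0$. Then $u$ is holomorphic with zero area, so $u\equiv x$. Call this zero $o$. The kernel at $o$ of the linearized first component consists of the pairs $(\xi,v)$ such that $\partial_{\bar\zeta}\xi=v$, $\xi(\partial\D)\subset\R^n$ and $\xi(\pm1)=0$. The first two conditions give $\xi=v\bar\zeta+\bar v\zeta+b$ with $b\in\R^n$. The third gives $b=0$ and $v\in i\R^n$. This kernel has dimension $n$, which equals the index, so the first component is a submersion at $o$. The integral term has zero derivative at $o$, and $\ell$ is onto on $i\R^n$. Hence $d\mathcal F(o)$ is onto, and $\tau$ acts by $-1$ on its one-dimensional kernel.

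\smallskip
\emph{Conclusion.} Fredholm maps are locally proper, so $\mathcal F$ is proper on the closure of an invariant neighborhood $\mathcal U$ of its zero set. The non-regular zeros form a compact set on which $\tau$ acts freely. We can therefore choose finitely many smooth bounded equivariant maps of finite-dimensional range, supported in $\mathcal U$ away from the fixed points of $\tau$, whose values span the cokernel at each of these zeros. Add to $\mathcal F$ a small generic linear combination of these maps. By Sard's theorem, the new zero set is a closed one-dimensional manifold. It is invariant under $\tau$, the only fixed point on it is $o$, and $\tau$ acts near $o$ as a reflection. Its quotient by $\tau$ is thus a compact one-dimensional manifold with exactly one boundary point, which is impossible.
\end{proof}

\section{Proof of the main results}\label{sec:main}

Each of the domains $\X_p^n$ and $X_{\Omega_p}$ contains the closures of its dilates by factors $\theta<1$. By Theorem~\ref{thm:normal}, every such dilate of one domain embeds in the other. So they have the same inner radius, the same outer radius, and the same infimum in Theorem~\ref{thm:cyl}. For the same reason, $X_{\Omega_p}\preceq B^{2n}(c)$ implies $R_S(\X^n_p)\le c$.

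\subsection{The outer radius}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:cyl}}]
Let $\kappa<\kappa_k(p)$, and note that $\kappa_k(p)\le a(p)$. A point of $T_k(\kappa)$ satisfies $2\pi V+(k+1)\rho_2\le\kappa$. Hence $2\pi V<a(p)$ and $\rho_2<g_p(V)$, that is, $T_k(\kappa)\subset X_{\Omega_p}$. By Proposition~\ref{prop:tangent}, the infimum is at least $\kappa_k(p)$.

For the reverse inequality, observe that $\X_p^n\subset\X_p^k\times\C^{n-k}$. If $k=1$, the first factor is a planar disc of area $A(p)=\kappa_1(p)$. It thus remains to prove that $R_S(\X_p^n)\le\kappa_n(p)$ for all $n\ge2$.

Let $v$ be a point where the minimum $c=\kappa_n(p)$ is attained, and put $\alpha=2\pi v$ and $\beta=g_p(v)$. Then $c=\alpha+(n+1)\beta$. If $\beta=0$, then $c=a(p)$ and~\eqref{eq:incl} suffices. Otherwise, let $P$ be the polygon of Proposition~\ref{prop:ball}. The point $(\alpha+\beta,\beta)$ is not in $\Omega_p$, by definition. The point $(\frac{n+1}nc,0)$ is not in $\Omega_p$, by Lemma~\ref{lem:g}(b). Proposition~\ref{prop:cc} then shows that $P\cap\Omega_p=\emptyset$, and Proposition~\ref{prop:ball} gives $X_{\Omega_p}\preceq B^{2n}(c)$.
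\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}, outer radius}]
For $p\ge2$, Theorem~\ref{thm:cyl} gives $R_S(\X_p^n)=\kappa_n(p)$. By Lemma~\ref{lem:g}(a), the function $2\pi v+(n+1)g_p(v)$ is convex, and its derivative goes from $(1-n)\pi<0$ to $2\pi-(n+1)\pi\sqrt{2/p}$. If $p\le(n+1)^2/2$, the minimum is attained at the right endpoint and equals $a(p)$. If $p>(n+1)^2/2$, it is attained only at the interior point $v_n$, and $\kappa_n(p)<a(p)$. The value for $p=\infty$ is~\eqref{eq:kinf}.

Let $p\le2$. By~\eqref{eq:incl}, $R_S(\X^n_p)\le A(p)$. Conversely, let $\varphi:X_{\Omega_p}\hookrightarrow B^{2n}(c)$, and let $0<t<A(p)$. On $L_t$ we have $\rho=(t/2,t/2)$, so $L_t\subset X_{\Omega_p}$. Since $X_{\Omega_p}$ is star-shaped, $\varphi^*\lambda_0-\lambda_0$ is exact. Hence every disc with boundary on $\varphi(L_t)$ has area in $\frac t2\Z$. For $n\ge3$, Theorem~\ref{thm:lag} gives $t\le c$. For $n=2$ the submanifold $L_t$ is a torus, and the theorem of Cieliebak and Mohnke quoted in the introduction gives the same inequality. Therefore $c\ge A(p)$.
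\end{proof}

\subsection{The inner radius}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}, inner radius}]
For $p\ge2$, the lower bound $A(p)$ follows from~\eqref{eq:incl}. The upper bound follows from the inclusion $\X_p^n\subset\X_p^1\times\C^{n-1}$ and the non-squeezing theorem.

Let $p\le2$. By~\eqref{eq:incl}, $r_S(\X^n_p)\ge a(p)$. If $n\ge3$, equality holds by Proposition~\ref{prop:strip}, because $\rho_1-\rho_2<a(p)$ on $X_{\Omega_p}$.

Now let $n=2$. The supremum of $\rho_1$ on $X_{\Omega_p}$ is $M(p)$. By~\eqref{eq:lie}, the domain $X_{\Omega_p}$ lies in a symplectic cylinder of capacity $M(p)$. Together with Proposition~\ref{prop:strip}, this gives
\[
r_S(\X_p^2)\le\min\{2a(p),M(p)\}.
\]
By Lemma~\ref{lem:g}(a), the infimum of $2\pi+g_p'$ is $\pi(2-\sqrt{2/p})$, and it is approached at the right endpoint. So $M(p)=a(p)$ for $1/2\le p\le2$, which settles this case, and $M(p)>a(p)$ for $p<1/2$.

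Finally, let $p<1/2$ and $0<c<\min\{2a(p),M(p)\}$. We have $c/2<a(p)$, and $c<M(p)\le A(p)$ by~\eqref{eq:incl}. So the convex set $\Omega_p$ contains the four vertices of $[0,c/2]^2$. It also contains a point with $m_1>c$. By Proposition~\ref{prop:diamond}, $B^4(c)\preceq X_{\Omega_p}$, and hence $r_S(\X_p^2)\ge c$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:rigid}}]
By H\"older's inequality, $B^{2n}(a(p))$ is the smallest centered ball containing $\X_p^n$ when $p\ge2$, and the largest centered ball contained in $\X_p^n$ when $p\le2$. The boundaries touch where $\|\xx\|=\|\yy\|$. So the problem in (a) is rigid if and only if $R_S(\X_p^n)=a(p)$, and the problem in (b) is rigid if and only if $r_S(\X_p^n)=a(p)$. We saw above that $\kappa_n(p)<a(p)$ for $p>(n+1)^2/2$, and that $M(p)>a(p)$ for $p<1/2$. Both claims now follow from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
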